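\documentclass[10pt,leqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,mathrsfs,enumerate,hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cores}{\operatorname{cores}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\cw}{\operatorname{cw}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
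\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\def\lp{\langle}
\def\rp{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{A derived Satake isomorphism in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the group of $\bbQ_p$-points of a split connected reductive group, $K$ a hyperspecial subgroup, and $\sigma$ an irreducible mod $p$ representation of $K$ whose highest weight is sufficiently regular and sufficiently small relative to $p$. We determine the Hecke $\Ext$-algebra $E_\sigma^*=\Ext^*_G(\ind_K^G\sigma,\ind_K^G\sigma)$ together with its Yoneda product. It is isomorphic to the torus-invariant Hodge cohomology of the basic affine space of the dual group, and also to an explicit algebra built from differential forms on the Lie algebra of a maximal torus. In degree $0$ this recovers the mod $p$ Satake isomorphism. It follows that $E_\sigma^*$ is graded-commutative and independent of $\sigma$, although graded-commutativity is known to fail for the trivial weight.
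\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\bG$ be a split connected reductive group over $\bbZ_p$, and put $G=\bG(\bbQ_p)$, $K=\bG(\bbZ_p)$ and $k=\mathbb F_p$. To an irreducible $k$-representation $\sigma$ of $K$ one attaches the spherical Hecke $\Ext$-algebra, or derived Hecke algebra,
\[ E_\sigma^*:=\bigoplus_{i\geq0}\Ext^i_G(\ind_K^G\sigma,\ind_K^G\sigma), \]
where $\Ext$ is taken among smooth representations. We begin with what is known about this algebra and its relatives.

\begin{enumerate}
\item Herzig's Satake isomorphism identifies $E^0_\sigma$ with the monoid algebra of the dominant cocharacters (\cite{Her}). For $\mathrm{GL}_n$ and generic $\sigma$, this is also the ring of functions on an irreducible component $\mathcal Z_\sigma$ of the Emerton--Gee stack (\cite{Lee}).

\item Replace $k$ by $\bbZ/\ell^n\bbZ$, where $p\equiv1\bmod\ell^n$ and $\ell$ is prime to the order of the Weyl group, and take the trivial weight. Venkatesh then proves a derived Satake isomorphism onto the Weyl-invariants in the corresponding algebra for the torus (\cite{Ven}).

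\item In characteristic $p$, Hecke $\Ext$-algebras arise from Schneider's description of the derived category of smooth representations (\cite{Sch}), and their formal properties are developed in \cite{OS} and \cite{KOS}. Ronchetti (\cite{Ron}) and Kozio{\l}--P\'epin (\cite{KP}) construct homomorphisms from $E_\sigma^*$ to the algebra for the torus, but these kill everything in degrees above the rank. Kozio{\l}, Ollivier and Stockton compute $E^*_\sigma$ for $\mathrm{SL}_2(\bbQ_p)$, $p\geq5$, and trivial $\sigma$, and find that it is not graded-commutative (\cite{KOS}). We know of no description of $E_\sigma^*$ for a simple group of higher rank.

\item \label{intro-4} The categorical $p$-adic Langlands conjecture (\cite{EGH}; see \cite{DEG} for $\mathrm{GL}_2(\bbQ_p)$) predicts that, for $\mathrm{GL}_n$ and generic $\sigma$, the algebra $E_\sigma^*$ is the $\Ext$-algebra of a line bundle on $\mathcal Z_\sigma$. Guided by this, Dotto and Le Hung computed $H^*(K,k)$ (\cite{DLH}). They announce joint work with Won on the Galois side of the prediction and on the subalgebra $\Ext_K^*(\sigma,\sigma)$.
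\end{enumerate}

The purpose of this article is to compute the whole algebra $E_\sigma^*$, for every $\bG$, when $\sigma$ is generic in the following sense. Let $\eta$ be the highest weight of $\sigma$. We require
\begin{equation}\label{H}
p>C\qquad\text{and}\qquad C\leq\lp\eta,\check\alpha\rp\leq p/C\quad\text{for every simple root $\alpha$,}
\end{equation}
where $C$ is a constant depending only on the root datum of $\bG$.

To state the answer, let $X^*$ and $X_*$ be the character and cocharacter lattices of a split maximal torus. Put $V=X^*\otimes k$ and $S=\Sym V$. Let $\Omega=S\otimes\ext V$ be the algebra of differential forms of $S$, graded so that $\chi\in V$ has degree $2$ and $\dd\chi$ has degree $1$. Inside $\Omega[X_*]$, consider the subalgebra $\bbA$ of all finite sums $\sum_\mu\omega_\mu z^\mu$ such that, for every positive root $\alpha$,
\begin{equation}\label{defA}
\alpha\text{ divides }\omega_\mu\ \text{ if }\lp\alpha,\mu\rp<0,\qquad\quad \alpha\text{ divides }i_{\check\alpha}\omega_\mu\ \text{ if }\lp\alpha,\mu\rp=0.
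\end{equation}
Here $i_{\check\alpha}$ denotes contraction. Set $A:=\bbA/V\bbA$. Finally, let $\hat\bG$ be the dual group over $k$, with Borel subgroup $\hat\bT\hat{\mathbf U}$, and let $\hat\bT$ act on $\hat\bG/\hat{\mathbf U}$ by conjugation. Assuming \eqref{H}, we prove:
\begin{enumerate}[i.]
\item there is an isomorphism of graded algebras $E_\sigma^*\cong A$ (Theorem \ref{thm:main});
\item the algebra $A$ is the invariant Hodge cohomology of $\hat\bG/\hat{\mathbf U}$ (Theorem \ref{thm:dual}), so that there is an isomorphism of graded algebras
\[ E_\sigma^*\ \cong\ \bigoplus_{i,j}H^i\big(\hat\bG/\hat{\mathbf U},\,\Omega^j\big)^{\hat\bT}, \]
with $H^i(\Omega^j)$ in degree $i+j$;
\item consequently $E_\sigma^*$ is graded-commutative and independent of $\sigma$, and for $\mathrm{GL}_n$ its quotient by the $E^0_\sigma$-torsion is the algebra of differential forms of $E^0_\sigma$ (Corollary \ref{cor:main}).
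\end{enumerate}

For $\mathrm{GL}_n$, the quotient of $\hat\bG/\hat{\mathbf U}$ by conjugation is the moduli stack of mod $p$ Fontaine--Laffaille modules (\cite{LLMPQ}). Point ii therefore has the shape suggested by item \eqref{intro-4}, but we prove nothing about the Emerton--Gee stack itself. Nor do we treat extensions of $\bbQ_p$. Some regularity of $\eta$ is necessary, by the example of \cite{KOS}. The upper bound in \eqref{H} comes from our comparison of group and Lie algebra cohomology.

The proof computes the trilinear form $\tr(a_2a_1a_0)$ on $E_\sigma^*$, which is a sum over triangles in the Bruhat--Tits building. We construct a basis of $E^*_\sigma$ whose elements factor through Kostant classes at both ends of a segment. For three basis elements, the regularity of $\eta$ then prescribes all three angles of any contributing triangle. Since the building has nonpositive curvature, the triangle must be flat, and a single term survives. We evaluate that term with a multiplicative spectral sequence and the Hopf trace formula.

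Several ingredients come from earlier work. The Lie algebra model of an Iwahori subgroup and the Koszul calculation in Subsection \ref{subsec:levi} are due to Dotto--Le Hung; we redo the latter because we need its functoriality in the Levi subgroup. Kostant's theorem is applied to regular weights much as in \cite{KP}. Proposition \ref{prop:lazard} is an integral form of Lazard's comparison theorem, in the spirit of \cite{HKN} and \cite{GG}. Section \ref{sec:dual} uses techniques from \cite{CL} and \cite{Tel}. The disjointness condition in Definition \ref{def:transverse} also governs the cup products studied in \cite{BK}.

\section{Hecke $\Ext$-algebras with weights}

\subsection{Notation}\label{subsec:notation}

Fix a split maximal torus $\bT$ of $\bG$, with roots $\Phi\supseteq\Phi^+$, Weyl group $W$ and half-sum of positive roots $\rho$. Let $r=\dim\bT$ and $d=\dim\bG$, and let $h\geq1$ be the largest Coxeter number of a component of $\Phi$. Choose a Chevalley basis $(X_\alpha)$ with $[X_\alpha,X_{-\alpha}]=\check\alpha\in\ft:=X_*\otimes\bbZ_p$. For $\mu\in X_*$ put $t_\mu=\mu(p)$.

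Levi subgroups $\bL$ always contain $\bT$. We use the notation $\Phi_L$, $\Phi_L^+=\Phi_L\cap\Phi^+$, $W_L$, $\rho_L$ and $L^0=\bL(\bbZ_p)$, and we write $\fl$ for the Lie algebra of $\bL_k$. A superscript $\bL$ denotes invariants under the algebraic group $\bL_k$.

Let $\mu\in\mathscr A:=X_*\otimes\mathbb R$. Its centralizer is a Levi subgroup $\bL_\mu$, with Weyl group $W_\mu$. We let $\fn_\mu$ be the $k$-Lie algebra spanned by the $X_\alpha$ with $\lp\alpha,\mu\rp>0$, and we put
\[ \Psi_\mu:=\{\alpha\in\Phi^+:\lp\alpha,\mu\rp<0\},\qquad \ell(\mu):=|\Psi_\mu|. \]

Let $\sigma$ be the simple $\bG_k$-module of highest weight $\eta$, with highest weight vector $v_\eta$. \textbf{We assume \eqref{H} throughout.} A quantity is \emph{bounded} if it is at most a constant depending only on the root datum. It is \emph{small} if it is at most such a constant times $1+\max_\alpha\lp\eta,\check\alpha\rp$. Only finitely many such constants occur, and $C$ is chosen large with respect to all of them. In particular, small integers are less than $p$. Two weights are \emph{close} if their difference is bounded, so distinct elements of $W\eta$ are never close.

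The weights of all $\bL_k$-modules below have small pairings with the coroots. Such modules are semisimple, and the simple ones are Weyl modules (\cite[II.5.6, II.6.17]{Jan}). Hence they decompose as in characteristic $0$.

\subsection{The Yoneda product}

For $x=gK\in G/K$ let $\sigma_x=g\otimes\sigma\subseteq\ind_K^G\sigma$. Write $G_x$, $G_{xy}$, $G_{xyz}$ for the stabilizers of one, two or three such points. By Frobenius reciprocity and the Mackey formula, an element $a\in E^*_\sigma$ is a $G$-invariant family
\[ a(x,y)\in H^*\big(G_{xy},\Hom(\sigma_x,\sigma_y)\big) \]
supported on finitely many $G$-orbits of pairs. The product is given by
\begin{equation}\label{yoneda}
(ba)(x,z)=\sum_{y\in G_{xz}\backslash G/K}\cores^{G_{xyz}}_{G_{xz}}\big(b(y,z)\cup a(x,y)\big).
\end{equation}
For trivial coefficients, see \cite[\S2]{Ven} and \cite[\S2.2]{KOS}. In general, take an injective resolution $\mathcal I$ of $\sigma$ over $K$. Then $\ind_K^G\mathcal I$ is a complex of injective $K$-representations, so classes are represented by invariant families of chain maps $\mathcal I_x\to\mathcal I_y[n]$. These compose like matrices, and summing over a $G_{xz}$-orbit is corestriction.

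The group $K$ has no $p$-torsion, and $H^d(K,k)$ is one-dimensional (\cite[\S2.3]{KOS}). Let $\int_K:H^d(K,k)\to k$ be an isomorphism, to be normalized in Subsection \ref{subsec:lie}, and extend it by zero to the other degrees. Put $\int_U=\int_K\circ\cores^U_K$ for $U\subseteq K$ open. With $x_0=K$, define $\tr(a)=\int_K\Tr a(x_0,x_0)$. By \eqref{yoneda} and the projection formula,
\begin{equation}\label{triple}
\tr(a_2a_1a_0)=\sum_{(x_1,x_2)\in K\backslash(G/K)^2}\ \int_{G_{x_0x_1x_2}}\Tr\big(a_2(x_2,x_0)\cup a_1(x_1,x_2)\cup a_0(x_0,x_1)\big).
\end{equation}

\subsection{The algebra $A$}

The conditions \eqref{defA} do define a subalgebra. Indeed, if $\lp\alpha,\mu+\nu\rp\leq0$, then either one of $\lp\alpha,\mu\rp$, $\lp\alpha,\nu\rp$ is negative or both vanish, and $i_{\check\alpha}$ is a derivation. Write $\bbA=\bigoplus_\mu\bbA_\mu z^\mu$ and $A=\bigoplus_\mu A_\mu$.

Let $\bL$ be a Levi subgroup and fix a basis $\chi_1,\dots,\chi_r$ of $X^*$. Since $p>C$, the ring $S^{W_L}$ is a polynomial ring in homogeneous elements $f_1,\dots,f_r$. The product of their degrees is $|W_L|$, and their Jacobian is a nonzero multiple of $\Delta_L:=\prod_{\alpha\in\Phi_L^+}\alpha$. Set
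\[ \Omega_L:=S\otimes\ext(\dd f_1,\dots,\dd f_r)\subseteq\Omega,\qquad \Lambda_L:=\Omega_L/V\Omega_L=\ext(\dd f_1,\dots,\dd f_r). \]
For $\bL'\subseteq\bL$, the inclusion $\Omega_L\subseteq\Omega_{L'}$ induces a map $\Lambda_L\to\Lambda_{L'}$, written $a\mapsto a|_{L'}$. The $r$-form component of an element of $\Omega_L$ can be written as $g\,\Delta_L\,\dd\chi_1\cdots\dd\chi_r$ with $g\in S$. Sending the element to $g(0)$ defines a linear form $\tr_L$ on $\Lambda_L$, and the pairing $\tr_L(ab)$ is nondegenerate.

\begin{definition}\label{def:transverse}
A triple $(\mu_0,\mu_1,\mu_2)$ in $X_*$ is \emph{transverse} if its sum is zero and the sets $\Psi_{\mu_i}$ are pairwise disjoint. The Levi subgroup of the triple is $\bL=\bigcap_i\bL_{\mu_i}$.
\end{definition}

For any triple with sum zero, the union of the $\Psi_{\mu_i}$ is $\Phi^+\smallsetminus\Phi_L$. Put $\Delta_\mu=\prod_{\alpha\in\Psi_\mu}\alpha$.

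\begin{lemma}\label{lem:A}\hfill
\begin{enumerate}
\item We have $\bbA_\mu=\Delta_\mu\Omega_{L_\mu}$. Multiplication by $\Delta_\mu z^\mu$ therefore gives a bijection $\Lambda_{L_\mu}\to A_\mu$, $a\mapsto[a]_\mu$, which raises degrees by $2\ell(\mu)$.
\item Let $\tr_A$ be $\tr_G$ on $A_0=\Lambda_G$ and zero on the other $A_\mu$. Then
\[ \tr_A\big([a_2]_{\mu_2}[a_1]_{\mu_1}[a_0]_{\mu_0}\big)=\tr_L(a_2|_L\,a_1|_L\,a_0|_L) \]
if the triple is transverse, and the left-hand side vanishes otherwise. The pairing $\tr_A(ab)$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Both sides are the intersections of their localizations at the height one primes $\fp$ of $S$, so we compare those. If $\fp$ contains no root of $\bL_\mu$, then $\Omega_{L_\mu}$ and $\Omega$ agree at $\fp$, and the claim is clear. Suppose $\fp=(\alpha)$ with $\alpha$ a root of $\bL_\mu$. The forms with $\alpha\mid i_{\check\alpha}\omega$ make up the exterior $S$-algebra on $\alpha\,\dd\alpha$ and the $\dd\chi$ with $\lp\chi,\check\alpha\rp=0$. This algebra contains the $\dd f_j$, because $\partial_{\check\alpha}f_j$ is anti-invariant under $s_\alpha$. The $\dd f_j$ generate it at $\fp$, because their Jacobian vanishes there to order one.

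(2) Suppose the sum of the triple is zero. Then $\Delta_{\mu_0}\Delta_{\mu_1}\Delta_{\mu_2}\Delta_L$ equals $\Delta_G$ times the product of the roots lying in two of the $\Psi_{\mu_i}$. This gives the formula. Nondegeneracy follows because $(\mu,-\mu,0)$ is transverse.
\end{proof}

\begin{example}
For $\mathrm{SL}_2$, with $z=z^{\check\alpha}$, the graded pieces of $A$ in degrees $0,1,2,3$ are
\[ k[z],\qquad zk[z]\,\dd\alpha,\qquad z^{-1}k[z^{-1}]\,\alpha,\qquad k[z^{-1}]\,\alpha\,\dd\alpha. \]
\end{example}

\subsection{Kostant classes}\label{subsec:kostant}

We write $\cC^*$ for Chevalley--Eilenberg complexes, $\delta$ for their differential, and $\xi_\alpha$ for the cochain dual to a root vector. Kostant's theorem holds in our range (\cite{Kos}, \cite{PT}, \cite{UGA}). It says that if $\nu$ is dominant and $M$ is simple of highest weight $\theta$, with small pairings $\lp\theta,\check\alpha\rp$, then $H^i(\fn_\nu,M)$ is the sum of the simple $\bL_\nu$-modules of highest weights $w(\theta+\rho)-\rho$. Here $w$ runs over the minimal representatives of $W_\nu\backslash W$ which have length $i$. We restate this in a form adapted to arbitrary $\mu\in\mathscr A$.

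Let $\tau_\mu$ be the simple $\bL_\mu$-module of highest weight $\eta+\sum_{\alpha\in\Psi_\mu}\alpha$, with highest weight vector $v_\mu$. This weight is the highest weight of $\ext\fn_{-\mu}\otimes\sigma$ and of $\ext\fn_\mu^*\otimes\sigma$, and it has multiplicity one in both. Projection onto, and inclusion of, the resulting summand $\tau_\mu$ are $\bL_\mu$-invariant cocycles
\[ \pi_\mu\in\cC^{\ell(\mu)}\big(\fn_{-\mu},\Hom(\sigma,\tau_\mu)\big),\qquad \iota_\mu\in\cC^{\ell(\mu)}\big(\fn_\mu,\Hom(\tau_\mu,\sigma)\big). \]
Up to scalars, $\pi_\mu$ sends $\bigwedge_{\Psi_\mu}X_\alpha\otimes v_\eta$ to $v_\mu$, and $\iota_\mu(v_\mu)=\bigwedge_{\Psi_\mu}\xi_{-\alpha}\otimes v_\eta$. Put $\kappa_\mu:=\iota_\mu\wedge\pi_\mu$. We fix the scalars so that the matrix coefficient of $\kappa_\mu$ from $v_\eta$ to $v_\eta$ contains the monomial
\begin{equation}\label{extremal}
\prod_{\alpha\in\Psi_\mu}(\xi_\alpha\wedge\xi_{-\alpha})
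\end{equation}
with coefficient $1$. Kostant's theorem now reads
\begin{equation}\label{kostant}
H_*(\fn_{-\mu},\sigma)\ \cong\ H^*(\fn_\mu,\sigma)\ \cong\ \bigoplus_{w\in W_\mu\backslash W}{}^w\tau_{w^{-1}\mu}.
\end{equation}
The summand indexed by $w$ lies in degree $\ell(w^{-1}\mu)$, and its extremal weights are close to $W_\mu w\eta$. The same holds with $(\bG,\sigma)$ replaced by $(\bL_\nu,\tau_\nu)$.

By Weyl's formula, the dimension of $\tau_\mu$ depends only on $\bL=\bL_\mu$. It equals
\begin{equation}\label{DL}
D_L:=\prod_{\alpha\in\Phi_L^+}\frac{\lp\eta+\rho,\check\alpha\rp}{\lp\rho_L,\check\alpha\rp}.
\end{equation}

\section{Cohomology of open compact subgroups}

\subsection{Bruhat--Tits theory}

We identify $\mathscr A$ with the standard apartment of the extended building, in such a way that $\lambda\in X_*$ is the point $t_\lambda K$. We use $t_\lambda$ to identify $\sigma_\lambda$ with $\sigma$. By a \emph{polytope} we mean the convex hull $\Sigma$ of a finite subset of $\mathscr A$ which meets $X_*$. Put $n_\alpha=\lceil\max_\Sigma\alpha\rceil$. The pointwise stabilizer $G_\Sigma$ is generated by $\bT(\bbZ_p)$ and the groups $\exp(p^{n_\alpha}\bbZ_pX_\alpha)$.

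Let $\bL=\bL_\Sigma$ be the Levi subgroup whose roots are those constant on $\Sigma$. Conjugation by $t_\lambda$, for any $\lambda\in\Sigma\cap X_*$, identifies $L^0$ with $G_\Sigma\cap\bL(\bbQ_p)$. The maximal normal pro-$p$ subgroup of $G_\Sigma$ has quotient $\bL(k)$. The reduction of the lattice $\ft\oplus\bigoplus_\alpha p^{n_\alpha}\bbZ_pX_\alpha$ is $\fl\ltimes\fq$, where $\fq=\fq_\Sigma$ is a nilpotent ideal spanned by the images of the $p^{n_\alpha}X_\alpha$ with $\alpha\notin\Phi_L$. It carries an action of $\bL_k$.

A \emph{coefficient module} for $\Sigma$ is either $k$ or a module $\Hom(M_1,M_2)$ of the following kind. Each $M_i$ is a simple $\bL_{\Sigma_i}$-module, for some polytope $\Sigma_i\subseteq\Sigma$, whose weights differ from $\eta$ by small elements of the root lattice. The groups $G_\Sigma$ and $\bL_k$ and the Lie algebra $\fq$ act on a coefficient module. Its weights are small, so below the invariants of $\bT(k)$ and of $\bT_k$ always coincide.

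\subsection{Passage to Lie algebras}\label{subsec:lie}

For an alcove $c\subseteq\mathscr A$, put $\fu_c=p\ft\oplus\bigoplus_\alpha p^{\lceil\alpha(c)\rceil}\bbZ_pX_\alpha$. A \emph{standard lattice} is a finite intersection $\fu$ of such lattices. We use the same term for the analogous lattices of a Levi subgroup. Brackets of $h+1$ elements of $\fu_c$ lie in $p\fu_c$, so $\bar\fu:=\fu/p\fu$ is nilpotent of class at most $h$. The group $U=\exp\fu$ is the intersection of the corresponding pro-$p$ Iwahori subgroups.

A finite $\fu$-module $M$ has \emph{height at most $N$} if there is a chain $M=M_0\supseteq\dots\supseteq M_N=0$ with $pM_j+\fu M_j\subseteq M_{j+1}$. The next result is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:lazard}
Let $\fu$ be a standard lattice and $M$ a $\fu$-module of small height. Then $U$ acts on $M$ by letting $\exp x$ act as $\sum_{n<p}x^n/n!$, and there is an isomorphism $H^*(U,M)\cong H^*(\fu,M)$. It is compatible with cup products, and natural in $M$ and in Lie algebra homomorphisms between standard lattices.
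\end{proposition}

Coefficient modules have small height. The action in the proposition is the given one, as one sees on the root subgroups and on the torus.

For $\chi\in X^*$ let $\vartheta_\chi$ be the cochain on $\fu$ which equals $\chi/p$ on $p\ft$ and vanishes on the root spaces. From now on $\xi_\alpha$ is dual to the basis vector $p^mX_\alpha$ of the lattice at hand. Put
\[ \vol_\fu=\vartheta_{\chi_1}\cdots\vartheta_{\chi_r}\prod_{\alpha\in\Phi^+}(\xi_\alpha\wedge\xi_{-\alpha}). \]
Since $\fu$ is unimodular, this is a basis of $H^d(U,\bbZ/p^n)$ for $n=1,2$.

\begin{lemma}\label{lem:vol}
If $\fu'\subseteq\fu$ are standard lattices of $\bG$, then $\cores^{U'}_U(\vol_{\fu'})=\vol_\fu$ in $H^d(U,k)$.
\end{lemma}

\begin{proof}
We can pass from $\fu$ to $\fu'$ by adding one alcove at a time along minimal galleries. Each step changes at most one exponent, and by one, so we may assume that the index is $p$. With coefficients in $\bbZ/p^2$ we have $\res(\vol_\fu)=p\vol_{\fu'}$ and $\cores\circ\res=p$. Hence $p\cores(\vol_{\fu'})=p\vol_\fu$, and the claim follows modulo $p$.
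\end{proof}

We may therefore \textbf{normalize $\int_K$} so that $\int_U\vol_\fu=(-1)^r$ for every standard lattice of $\bG$ with $U\subseteq K$.

Now let $\Sigma$ be a polytope, and choose a positive system of $\Phi_L$. The preimage in $G_\Sigma$ of the corresponding maximal unipotent subgroup of $\bL(k)$ is a pro-$p$ Sylow subgroup $U=\exp\fu$. The lattice $\fu$ has the exponents $n_\alpha$, increased by one for the negative roots of $\bL$. It is standard: take the alcoves containing the points $x-\epsilon\zeta$, where $x$ runs over the relative interior of $\Sigma$ and $\zeta$ is a generic vector on which the chosen roots are positive. We have $[G_\Sigma:U]\equiv(-1)^r\bmod p$. Thus if $0\in\Sigma$, then
\begin{equation}\label{berezin}
u|_U=\Big(\int_{G_\Sigma}u\Big)\vol_\fu\qquad\text{for all }u\in H^d(G_\Sigma,k).
\end{equation}
In the same way, let $\int_L:H^*(L^0,k)\to k$ be the coefficient of the volume form after restriction to the Sylow subgroup defined by $\Phi_L^+$.

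\begin{lemma}\label{lem:stable}
For a coefficient module $M$, restriction is an isomorphism $H^*(G_\Sigma,M)\to H^*(U,M)^{\bT(k)}$.
\end{lemma}

\begin{proof}
Put $J=\bT(\bbZ_p)U$, so that the target is $H^*(J,M)$. For a simple root $\gamma$ of $\bL$, let $J_\gamma\supseteq J$ be the preimage of the corresponding minimal parabolic subgroup. Its pro-$p$ radical $J_\gamma^+$ comes from a standard lattice. We have $\ind_J^{J_\gamma}k=k\oplus\mathrm{St}$, where $\mathrm{St}$ is simple and projective for $J_\gamma/J_\gamma^+$ and has dimension $p$. By Proposition \ref{prop:lazard}, the composition factors of $H^*(J_\gamma^+,M)$ have small dimension. Hence
\[ H^*(J_\gamma,M\otimes\mathrm{St})=\big(H^*(J_\gamma^+,M)\otimes\mathrm{St}\big)^{J_\gamma}=0. \]
The finite Hecke algebra $\operatorname{End}(\ind_J^{G_\Sigma}k)$, with its standard basis $(\mathsf h_w)_{w\in W_L}$, acts on $H^*(J,M)=H^*(G_\Sigma,M\otimes\ind_J^{G_\Sigma}k)$. The projector onto the summand induced from $\mathrm{St}$ is $-\mathsf h_{s_\gamma}$, so each $\mathsf h_{s_\gamma}$ acts by zero. Therefore $\sum_w\mathsf h_w$ acts as the identity. This element is the projector onto the constant functions.
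\end{proof}

\subsection{Symbols}

\begin{proposition}\label{prop:ss}
Let $\Sigma$ be a polytope, with associated $\bL$ and $\fq$, and let $M$ be a coefficient module. There is a spectral sequence converging to $H^*(G_\Sigma,M)$ with
\[ \mathsf E_1^{j,i}=\cC^j(\fq,M)^{\bL}\otimes H^i(L^0,k),\qquad \mathsf E_2^{j,i}=H^j(\fq,M)^{\bL}\otimes H^i(L^0,k). \]
It has the following properties.
\begin{enumerate}
\item It is multiplicative, and natural in $M$ and under conjugation by the normalizer of $\bT$.
\item It is compatible with restriction to $G_{\Sigma'}$ for $\Sigma'\supseteq\Sigma$. The map on $\mathsf E_1$ is restriction to $L'^0$ on the second factor. On the first factor it keeps $\xi_\alpha$ if $n_\alpha(\Sigma')=n_\alpha(\Sigma)$ and kills it otherwise.
\item Suppose $0\in\Sigma$, and let $\vol_\fq=\prod_{\Phi^+\smallsetminus\Phi_L}(\xi_\alpha\wedge\xi_{-\alpha})$. If $u\in H^d(G_\Sigma,k)$ is represented by $\vol_\fq\otimes a$, then $\int_{G_\Sigma}u=\int_La$.
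\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\fu$ as above, and let $\fri\subseteq\fu$ be its intersection with the Lie algebra of $\bL$. Then $\bar\fu/\bar\fri=\fq$ as $\bar\fri$-modules. By Proposition \ref{prop:lazard} and Lemma \ref{lem:stable}, the complex $\cC^*(\bar\fu,M)^{\bT}$ computes $H^*(G_\Sigma,M)$, and $\cC^*(\bar\fri,k)^{\bT}$ computes $H^*(L^0,k)$. Filter the first complex by the number of factors $\xi_\alpha$ with $\alpha\notin\Phi_L$. This is the Hochschild--Serre filtration for the subalgebra $\bar\fri$. It is multiplicative, and
\[ \mathsf E_1^{j,i}=H^i\big(\bar\fri,\ext^j\fq^*\otimes M\big)^{\bT}. \]

Let $\fn\subseteq\fl$ be spanned by the chosen positive roots. Then $\bar\fri=\fn\ltimes\fl/\fn$, and the abelian ideal $\fl/\fn$ acts trivially on the coefficients. Let $M'$ be a simple constituent of $\ext^j\fq^*\otimes M$, of highest weight $\theta$. If $H^*(\bar\fri,M')^{\bT}\neq0$, then $H^*(\fn,M')$ has a weight $-\beta$ with $\beta$ a weight of $\ext(\fl/\fn)^*$, that is, a sum of distinct positive roots. By Kostant's theorem, $w(\theta+\rho_L)=\rho_L-\beta$ for some $w\in W_L$, where $\rho_L$ refers to the chosen system. The right-hand side has norm at most $|\rho_L|$, which forces $\theta=0$. This gives the stated $\mathsf E_1$-page.

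For reasons of weight, $[\bar\fri,\fq]$ has no component in $\bar\fri$. So the part of $\delta$ which raises the filtration by exactly one is the differential of $\cC^*(\fq,M)$. This gives $\mathsf E_2$.

Two choices of positive system are conjugate under $L^0$, which acts trivially on $\mathsf E_1$ and on the abutment. Hence the choice does not matter, and (1) follows. For (2), choose the positive system of $\Phi_L$ so that $U'\subseteq U$. Then $(\bar\fu',\bar\fri')\to(\bar\fu,\bar\fri)$ is a map of pairs, and it induces the stated map. Point (3) follows from \eqref{berezin}.
\end{proof}

We say that a class has \emph{symbol} $s\in\mathsf E_1^{j,i}$ if it is represented by a cocycle in the $j$th step of the filtration whose image in $\mathsf E_1^{j,i}$ is $s$. A symbol may be zero. The symbol of a restriction or of a product is the restriction or the product of the symbols.

\begin{lemma}\label{lem:bound}
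Suppose that $\fq\to\fn_1\times\fn_2$ is an $\bL$-equivariant surjection with kernel $\fr$, and that $\fq$ acts on $M_i$ through $\fn_i$. Then $H^*(\fq,\Hom(M_1,M_2))^{\bL}$ is a graded subquotient of
\[ \Hom_{\bL}\big(H_*(\fn_1,M_1),\,H^*(\fn_2,M_2)\otimes\ext\fr^*\big). \]
\end{lemma}

\begin{proof}
Since $\fq$ is nilpotent, $H^*(\fr,k)$ has an $\bL$-stable filtration on whose graded pieces $\fq$ acts trivially. Apply the Hochschild--Serre spectral sequence for $\fr$ and the K\"unneth formula.
\end{proof}

\subsection{Levi subgroups}\label{subsec:levi}

For $\alpha\in\Phi^+$, put $c_\alpha=-\lp\eta+\rho,\check\alpha\rp\in k^\times$.

\begin{proposition}\label{prop:levi}
There are isomorphisms of graded algebras $\Lambda_L\cong H^*(L^0,k)$, compatible with restriction to smaller Levi subgroups, under which
\[ D_L\int_L=\Big(\prod_{\alpha\in\Phi_L^+}c_\alpha\Big)\tr_L. \]
\end{proposition}

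\begin{proof}
Take $\fri$ and $\fn$ for the system $\Phi^+_L$, and let $\mathfrak b\supseteq\fn$ be the Borel subalgebra of $\fl$. The image of $p\ft$ is central in $\bar\fri$, so $\cC^*(\bar\fri,k)^{\bT}=\mathcal R\otimes\ext V$. Here $\mathcal R=\cC^*(\fn,\ext(\fl/\mathfrak b)^*)^{\bT}$, the second factor is generated by the $\vartheta_\chi$, and
\[ \delta\vartheta_\chi=\cw(\chi):=-\sum_{\alpha\in\Phi_L^+}\lp\chi,\check\alpha\rp\,\xi_\alpha\wedge\xi_{-\alpha}. \]
Over $\mathbb C$, the complex $\mathcal R$ computes the Hodge cohomology of the flag variety of $\bL$ (\cite{Bott}), and $\cw$ is the Chern--Weil map. By Borel's theorem, $\cw$ then induces an isomorphism $S/(f_1,\dots,f_r)\cong H^*(\mathcal R)$. The same holds over $k$, since $\mathcal R$ is a finite complex defined over $\bbZ$ and $p>C$.

Extend $\cw$ to $\Omega$ by $\dd\chi\mapsto\vartheta_\chi$. Let $f\in S^{W_L}$ be homogeneous of degree $m$ with $0<m<p$. Choose $b_f\in\mathcal R$ with $\delta b_f=\cw(f)$. By Euler's identity,
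\[ y_f:=\tfrac1m\cw(\dd f)-b_f \]
is a cocycle. Its class does not depend on $b_f$, because $H^{\mathrm{odd}}(\mathcal R)=0$. The class is therefore linear in $f$ and compatible with restriction. If $f=gg'$ with invariants $g,g'$ of positive degree, take $b_f=b_g\cw(g')$. Then
\[ my_f=\delta\big(\deg(g)\,b_{g'}y_g+b_g\cw(\dd g')\big). \]
So $\dd f\mapsto y_f$ defines homomorphisms $\Lambda_L\to H^*(L^0,k)$ which are compatible with restriction.

Filter $\mathcal R\otimes\ext V$ by the number of factors $\vartheta_\chi$. The first page is the Koszul complex of the complete intersection $S/(f_1,\dots,f_r)$, whose homology is the exterior algebra on the $\dd f_j$. The $y_{f_j}$ lift these generators, so our homomorphism is bijective.

Finally, $y_{f_1}\cdots y_{f_r}$ has top degree, so it equals $|W_L|^{-1}\cw(\dd f_1\cdots\dd f_r)$. If $f\in S$ has degree $n=|\Phi_L^+|$, then $\cw(f)$ is $(-1)^n(\prod_{\Phi_L^+}\partial_{\check\alpha})f$ times $\prod_{\Phi_L^+}(\xi_\alpha\wedge\xi_{-\alpha})$. Weyl's denominator formula gives $(\prod\partial_{\check\alpha})\Delta_L=|W_L|\prod\lp\rho_L,\check\alpha\rp$. Hence $\int_L=(-1)^n\prod\lp\rho_L,\check\alpha\rp\cdot\tr_L$, and we conclude with \eqref{DL}.
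\end{proof}

From now on we identify $\Lambda_L$ with $H^*(L^0,k)$.

\section{The spherical Hecke $\Ext$-algebra of a generic weight}

\subsection{Parahoric subgroups}

For $\mu\in X_*$ let $P_\mu=G_{[0,\epsilon\mu]}$, with $\epsilon>0$ sufficiently small. This is the parahoric subgroup of $K$ which reduces to the parabolic subgroup with Lie algebra $\fl_\mu\oplus\fn_{-\mu}$. Both $P_\mu$ and $P_{-\mu}$ act on $\tau_\mu$ through $\bL_\mu(k)$.

\begin{lemma}\label{lem:half}
For each $a\in\Lambda_{L_\mu}$ there is a unique class $\boldsymbol\pi_\mu(a)\in\Ext^*_{P_\mu}(\sigma,\tau_\mu)$ with symbol $\pi_\mu\otimes a$. There is a unique class $\boldsymbol\iota_\mu\in\Ext^{\ell(\mu)}_{P_{-\mu}}(\tau_\mu,\sigma)$ with symbol $\iota_\mu\otimes1$.
\end{lemma}

\begin{proof}
For $P_\mu$ we have $\fq=\fn_{-\mu}\ltimes\fr$, where $\fr$ has the weights of $\fn_\mu$ and acts trivially on the coefficients. By Lemma \ref{lem:bound}, the space $H^*(\fq,\Hom(\sigma,\tau_\mu))^{\bL_\mu}$ is a subquotient of
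\[ \Hom_{\bL_\mu}\big(H_*(\fn_{-\mu},\sigma),\,\tau_\mu\otimes\ext\fr^*\big). \]
The constituents of $\tau_\mu\otimes\ext\fr^*$ have highest weights close to $\eta$, so only the summand $\tau_\mu$ of \eqref{kostant} contributes. The central cocharacter $\mu$ acts on $\ext^j\fr^*$ with negative weights for $j>0$, so only $j=0$ contributes. The space is therefore spanned by $\pi_\mu$, which is nonzero already on the subalgebra $\fn_{-\mu}$. Thus $\mathsf E_2$ is concentrated in one column, and the first claim follows. The second is proved in the same way.
\end{proof}

\begin{lemma}\label{lem:vertex}
Let $\mu,\nu\in X_*$ and $g\in K$. If $g\notin P_{-\mu}P_\nu$, then $\Ext^*_{P_{-\mu}\cap gP_\nu g^{-1}}(\tau_\mu,{}^g\tau_\nu)=0$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition we may assume that $g$ lifts an element $w\notin W_\mu W_\nu$. The group is then $G_\Sigma$, where $\Sigma$ is the convex hull of $0$, $-\epsilon\mu$ and $\epsilon w\nu$, and $\bL=\bL_\mu\cap\bL_{w\nu}$. The Lie algebra $\fq$ surjects onto $\fn_1\times\fn_2$, where $\fn_1=\fl_\mu\cap\fn_{-w\nu}$ and $\fn_2=\fl_{w\nu}\cap\fn_\mu$. Let $\fr$ be the kernel.

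Apply \eqref{kostant} to $\bL_\mu$ and to $\bL_{w\nu}$. The constituents of $H_*(\fn_1,\tau_\mu)$ have extremal weights close to $W_\mu\eta$. Those of $H^*(\fn_2,{}^w\tau_\nu)\otimes\ext\fr^*$ have extremal weights close to $wW_\nu\eta$. Since $W_\mu$ and $wW_\nu$ are disjoint, there is no common constituent. By Lemma \ref{lem:bound}, we get $\mathsf E_2=0$.
\end{proof}

\subsection{A basis}

The stabilizer $G_{[0,\mu]}$ of the pair $(K,t_\mu K)$ is contained in $P_\mu$ and in $t_\mu P_{-\mu}t_\mu^{-1}$. Its two resulting actions on $\tau_\mu$ agree.

\begin{definition}
For $\mu\in X_*$ and $a\in\Lambda_{L_\mu}$, let $T_\mu(a)\in E^*_\sigma$ be the element supported on the $G$-orbit of $(K,t_\mu K)$ whose value at this pair is $(t_\mu)_*\boldsymbol\iota_\mu\cup\boldsymbol\pi_\mu(a)$.
\end{definition}

This value has symbol $\kappa_\mu\otimes a$. The element $T_0(1)$ is the unit of $E_\sigma^*$.

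\begin{proposition}\label{prop:basis}
The maps $T_\mu$ induce a bijection $\bigoplus_{\mu\in X_*}\Lambda_{L_\mu}\to E^*_\sigma$.
\end{proposition}

\begin{proof}
For $\Sigma=[0,\mu]$ we have $n_\alpha=\max(0,\lp\alpha,\mu\rp)$, and so $\fq=\fn_{-\mu}\times\fn_\mu$. The first factor acts only on the fibre $\sigma_0$ and the second only on the fibre $\sigma_\mu$. By the K\"unneth formula and \eqref{kostant},
\[ H^*\big(\fq,\Hom(\sigma_0,\sigma_\mu)\big)^{\bL_\mu}=\Hom_{\bL_\mu}\big(H_*(\fn_{-\mu},\sigma),H^*(\fn_\mu,\sigma)\big) \]
has the basis ${}^w\kappa_{w^{-1}\mu}$, indexed by $w\in W_\mu\backslash W$. The value of $T_{w^{-1}\mu}(a)$ at $(K,t_\mu K)$ has symbol ${}^w\kappa_{w^{-1}\mu}\otimes{}^wa$. As $w$ varies and $a$ runs over a basis, these symbols form a basis of $\mathsf E_2$. Hence the spectral sequence degenerates, and the corresponding classes form a basis of the part of $E_\sigma^*$ supported on $Kt_\mu K$. We conclude with the Cartan decomposition.
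\end{proof}

\subsection{Triangles in the building}

Fix $\mu_i\in X_*$ and $a_i\in\Lambda_{L_{\mu_i}}$, indexed by $i\in\bbZ/3\bbZ$. We apply \eqref{triple} to the elements $T_{\mu_i}(a_i)$.

\begin{proposition}\label{prop:flat}
A term of \eqref{triple} vanishes unless $\mu_0+\mu_1+\mu_2=0$ and $(x_1,x_2)$ lies in the $K$-orbit of $(t_{\mu_0}K,\,t_{\mu_0+\mu_1}K)$.
\end{proposition}

\begin{proof}
Consider a nonzero term. Each pair $(x_i,x_{i+1})$ lies in the $G$-orbit of $(K,t_{\mu_i}K)$. Fix $i$, and move the triple by an element of $G$ so that
\[ x_{i-1}=t_{-\mu_{i-1}}K,\qquad x_i=K,\qquad x_{i+1}=gt_{\mu_i}K\quad\text{with }g\in K. \]
The class under the integral is the trace of a product of six factors, which we may permute cyclically at the cost of a sign. Two consecutive factors form $g_*\boldsymbol\pi_{\mu_i}(a_i)\cup\boldsymbol\iota_{\mu_{i-1}}$. This is the restriction of a class in an $\Ext$-group of the kind considered in Lemma \ref{lem:vertex}. Hence
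\begin{equation}\label{angle}
g\in P_{-\mu_{i-1}}P_{\mu_i}.
\end{equation}

We now pass to the semisimple building, which is a CAT(0) space. Let $(\,,)$ be the $W$-invariant form on $\mathscr A$ defining its metric; its kernel consists of the central directions. The group $P_\nu$ fixes an initial segment of the geodesic from $K$ to $t_\nu K$. So by \eqref{angle}, the angle of the triangle at $x_i$ equals the Euclidean angle between $-\mu_{i-1}$ and $\mu_i$. The CAT(0) law of cosines (\cite[II.1.9]{BH}) gives
\begin{equation}\label{cosine}
|\mu_{i+1}|^2\ \geq\ |\mu_{i-1}|^2+|\mu_i|^2+2(\mu_{i-1},\mu_i).
\end{equation}
If $|\mu_{i-1}|$ or $|\mu_i|$ is zero, then two vertices coincide and \eqref{cosine} holds trivially. Summing \eqref{cosine} over $i$, we find
\[ 0\ \geq\ |\mu_0+\mu_1+\mu_2|^2. \]
The sum $\mu_0+\mu_1+\mu_2$ also pairs to zero with every character of $\bG$, because the triangle closes up. It is therefore zero, and \eqref{cosine} is an equality.

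When equality holds in the law of cosines, the convex hull of the triangle is isometric to a possibly degenerate Euclidean triangle (\cite[II.2.9]{BH}). A convex subset of the building which is isometric to a subset of a Euclidean space lies in an apartment (\cite[Thm. 11.53]{AB}). After moving the triple we may thus assume that $x_0=t_{-\mu_0}K$, $x_1=K$ and $x_2=t_{w\mu_1}K$ for some $w\in W$. By \eqref{angle} we have $w\in W_{\mu_0}W_{\mu_1}$. Acting by $W_{\mu_0}$, we arrive at $x_2=t_{\mu_1}K$.
\end{proof}

\subsection{Triple products}

Suppose that $\mu_0+\mu_1+\mu_2=0$. Let $\Sigma$ be the triangle in $\mathscr A$ with vertices $x_0=0$, $x_1=\mu_0$ and $x_2=\mu_0+\mu_1$. Then $\bL=\bL_\Sigma$ is the Levi subgroup of the triple. We restrict the three cochains $\kappa_{\mu_i}$ from the edges to $\fq=\fq_\Sigma$, as in Proposition \ref{prop:ss}(2).

\begin{lemma}\label{lem:constant}
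If the triple is transverse, then $\Tr(\kappa_{\mu_2}\wedge\kappa_{\mu_1}\wedge\kappa_{\mu_0})=D_L\vol_\fq$.
\end{lemma}

\begin{proof}
We abbreviate the subscript $\mu_i$ to $i$ in $\tau$, $\pi$, $\iota$, $\kappa$, $v$ and $\Psi$. Expand the trace using weight bases. Since the $\Psi_i$ partition $\Phi^+\smallsetminus\Phi_L$, the product of the three terms \eqref{extremal} is $\vol_\fq$. We call this the extremal term, and we must show that the whole sum is $D_L$ times it.

\emph{Step 1: three chain maps.} On the three vertices, a root outside $\Phi_L$ attains its maximum either at a single vertex $x_i$ or at exactly two vertices $x_i,x_{i+1}$. Let $\fv_i$ and $\fe_i$ be the spans of the corresponding root vectors, so that $\fq=\bigoplus_i(\fv_i\oplus\fe_i)$ as a vector space. We have
\[ \fv_i=\fn_{\mu_{i-1}}\cap\fn_{-\mu_i},\qquad \fe_i=\fl_{\mu_i}\cap\fn_{-\mu_{i+1}}=\fl_{\mu_i}\cap\fn_{\mu_{i-1}}. \]
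The nilpotent Lie algebra $\fq_i=\fe_{i-1}\oplus\fv_i\oplus\fe_i$ has $\fv_i$ as an ideal, with quotient $\fe_{i-1}\times\fe_i$. It acts on $\tau_{i-1}$ and $\tau_i$ through the two factors.

On restriction to $\Sigma$, the variables of $\iota_{i-1}$ and $\pi_i$ which survive are those belonging to $\fq_i$. Being invariant under the Levi subgroups, $\iota_{i-1}$ and $\pi_i$ extend to cocycles on $\fl_{\mu_{i-1}}\oplus\fn_{\mu_{i-1}}$ and $\fl_{\mu_i}\oplus\fn_{-\mu_i}$, both of which contain $\fq_i$. Thus $\theta_i:=\pi_i\wedge\iota_{i-1}$ is a cocycle in $\cC^*(\fq_i,\Hom(\tau_{i-1},\tau_i))$. Define
\[ \Theta_i:\cC^*(\fe_{i-1},\tau_{i-1})\longrightarrow\cC^*(\fe_i,\tau_i),\qquad \phi\longmapsto\int_{\fe_{i-1}\oplus\fv_i}\theta_i\wedge\phi. \]
Here the integral takes the coefficient of the volume form of the ideal $\fe_{i-1}\oplus\fv_i$, written on the left. Since $\fq_i$ is nilpotent, $\Theta_i$ commutes with $\delta$ up to the sign given by its degree. It is $\bL$-equivariant up to a twist by a bounded character. The composite $\Theta=\Theta_0\Theta_2\Theta_1$ is an $\bL$-equivariant chain endomorphism of $\cC^*(\fe_0,\tau_0)$ of degree $0$.

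\emph{Step 2: the sum is a supertrace.} By cyclicity, $\Tr(\kappa_2\kappa_1\kappa_0)=\pm\Tr(\theta_0\theta_2\theta_1)$. Up to a sign, $\Theta$ is the integral operator whose kernel is $\theta_0\theta_2\theta_1$, with the $\fe_0$-variables in $\theta_0$ renamed $\xi'$ and regarded as output variables. Let $I$ be a set of roots of $\fe_0$, with complement $I^c$. The kernel $\xi_{I^c}\xi'_I$ sends $\xi_I$ to $(-1)^{|I|}(\int\xi_{I^c}\xi_I)\,\xi'_I$, and kernels $\xi_{I^c}\xi'_{I'}$ with $I'\neq I$ contribute to neither trace. So the coefficient of $\vol_\fq$ in $\Tr(\kappa_2\kappa_1\kappa_0)$ is the supertrace of $\Theta$. This equality holds term by term, up to one overall sign.

\emph{Step 3: one constituent contributes.} By the Hopf trace formula, we may compute the supertrace on $H^*(\fe_0,\tau_0)$. By \eqref{kostant}, the constituents of this $\bL$-module are indexed by the cosets $W_Lw\subseteq W_{\mu_0}$, and they have extremal weights close to $W_Lw\eta$. The constituents of $H^*(\fe_1,\tau_1)$ have extremal weights close to $W_{\mu_1}\eta$. As $W_{\mu_0}\cap W_{\mu_1}=W_L$, the map $\Theta_1$ kills every constituent except the one with $w=1$. That constituent is $\tau_{\mu_0-\epsilon\mu_1}$, which has dimension $D_L$. Its highest weight vector is the class of $\phi_0$, where $\phi_i$ denotes the product of $v_i$ and the $\xi_\beta$ for all negative roots $\beta$ of $\fe_i$.

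\emph{Step 4: the eigenvalue.} By transversality, $-\Psi_{i-1}$ is the set of negative roots of $\fv_i\oplus\fe_i$, and $\Psi_i$ is the set of positive roots of $\fe_{i-1}\oplus\fv_i$. Hence $\iota_{i-1}\wedge\phi_{i-1}$ is a multiple of $v_\eta$ times the product of the $\xi_\beta$ over all negative roots of $\fq_i$. For the integral to be nonzero, the cochain $\pi_i$, of degree $|\Psi_i|$, must supply exactly the variables indexed by $\Psi_i$. So $\Theta_i\phi_{i-1}$ is a multiple of $\phi_i$, and only one monomial contributes to it.

It follows that $\phi_0$ is an eigenvector of $\Theta$, and that its diagonal entry corresponds in Step 2 to the extremal term alone. By Step 3, the supertrace is $D_L$ times the contribution of $\phi_0$.
\end{proof}

\begin{proposition}\label{prop:triple}
If $(\mu_0,\mu_1,\mu_2)$ is transverse, with Levi subgroup $\bL$, then
\[ \tr\big(T_{\mu_2}(a_2)T_{\mu_1}(a_1)T_{\mu_0}(a_0)\big)=D_L\int_La_2|_L\,a_1|_L\,a_0|_L. \]
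Otherwise the left-hand side vanishes.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:flat}, we may assume that the sum of the triple is zero, and only the triangle $\Sigma$ contributes. The class to be integrated over $G_\Sigma$ has symbol
\[ \Tr(\kappa_{\mu_2}\wedge\kappa_{\mu_1}\wedge\kappa_{\mu_0})\otimes a_2|_L\,a_1|_L\,a_0|_L \]
in filtration degree $2\sum_i\ell(\mu_i)$. No signs appear, since the $\kappa_{\mu_i}$ have even degree. If the triple is not transverse, this filtration degree exceeds $\dim\fq$, so the class is zero. If it is transverse, we apply Lemma \ref{lem:constant} and Proposition \ref{prop:ss}(3).
\end{proof}

\subsection{The Satake isomorphism}

\begin{theorem}\label{thm:main}
Assume \eqref{H}. The linear map
\[ \mathcal T:A\longrightarrow E_\sigma^*,\qquad [a]_\mu\longmapsto\Big(\prod_{\alpha\in\Psi_\mu}c_\alpha\Big)\,T_\mu(a) \]
is an isomorphism of graded $k$-algebras.
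\end{theorem}

\begin{proof}
The map preserves degrees and units. It is bijective by Lemma \ref{lem:A} and Proposition \ref{prop:basis}. For a transverse triple, $\Phi^+$ is the disjoint union of $\Phi_L^+$ and the three sets $\Psi_{\mu_i}$. Hence Propositions \ref{prop:triple} and \ref{prop:levi} and Lemma \ref{lem:A} give
\[ \tr\big(\mathcal T(b_2)\mathcal T(b_1)\mathcal T(b_0)\big)=\Big(\prod_{\alpha\in\Phi^+}c_\alpha\Big)\tr_A(b_2b_1b_0)\qquad\text{for all }b_0,b_1,b_2\in A. \]
Given $b_0$ and $b_1$, write $\mathcal T(b_1)\mathcal T(b_0)=\mathcal T(b)$. Applying the identity to $(b_2,b_1,b_0)$ and to $(b_2,b,1)$ gives $\tr_A(b_2b_1b_0)=\tr_A(b_2b)$ for every $b_2$. By nondegeneracy, $b=b_1b_0$.
\end{proof}

\begin{corollary}\label{cor:main}
Assume \eqref{H}.
\begin{enumerate}
\item The algebra $E_\sigma^*$ is graded-commutative, carries an additional grading by $X_*$, and is independent of $\sigma$ up to isomorphism.
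\item The quotient of $E^*_\sigma$ by its $E^0_\sigma$-torsion is the subalgebra $\bigoplus_{\mu\text{ dominant}}\ext(V^{W_\mu})\,z^\mu$ of $(\ext V)[X_*]$. For $\mathrm{GL}_n$, this is the algebra of K\"ahler differential forms of $E_\sigma^0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Point (1) is clear. For (2), note that $A^0$ is spanned by the $z^\lambda$ with $\lambda$ dominant. Consider the homomorphism $A\to(\ext V)[X_*]$ induced by $\Omega\to\Omega/V\Omega$. Its image is as stated, by Lemma \ref{lem:A}(1), and is torsion-free. If $\omega\in\bbA_\mu\cap V\Omega$, choose a dominant $\lambda$ such that $\lambda+\mu$ is strictly dominant. Then $\bbA_{\lambda+\mu}=\Omega$, so $z^\lambda$ kills the class of $\omega z^\mu$. Hence the kernel is torsion.

For $\mathrm{GL}_n$ we have $A^0=k[z^{\lambda_1},\dots,z^{\lambda_{n-1}},z^{\pm\lambda_n}]$, where the $\lambda_i$ are the fundamental cocharacters. The space $V^{W_\mu}$ is spanned by $\lambda_n$ and by the $\lambda_i$ which occur in $\mu$. Sending $\dd z^{\lambda_i}$ to $z^{\lambda_i}\dd\lambda_i$ gives the last claim.
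\end{proof}

\section{The dual group}\label{sec:dual}

The torus $\hat\bT$ has character group $X_*$, and $\hat{\mathbf U}$ corresponds to the positive coroots. Put $Y=\hat\bG/\hat{\mathbf U}$, and let $\mathcal B$ be the flag variety of $\hat\bG$. A nondegenerate $W$-invariant form identifies $X_*\otimes k$ with $V$, and each $\check\alpha$ with a nonzero multiple of $\alpha$. Then $\operatorname{Spec}S$ is the Lie algebra of $\hat\bT$, and $H^0(\hat\bT,\Omega^*)\otimes S=\Omega[X_*]$ via $\dd\log z^\lambda=\dd\lambda$.

Let $\mathcal H=H^*(Y,\Omega_Y^*)^{\hat\bT}$, where invariants are taken for conjugation. Right translation by $\hat\bT$ gives a grading $\mathcal H=\bigoplus_{\mu\in X_*}\mathcal H_\mu$.

\begin{theorem}\label{thm:dual}
For $p>C$, there is an isomorphism of graded $k$-algebras $\mathcal H\cong A$ which sends $\mathcal H_\mu$ to $A_\mu$.
\end{theorem}

We first bound the size of $\mathcal H_\mu$.

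\begin{lemma}\label{lem:size}
We have $\dim\mathcal H_\mu\leq2^r$.
\end{lemma}

\begin{proof}
We have $\mathcal H_\mu=H^*(\mathcal B,\mathcal F)^{\hat\bT}$ with $\mathcal F=\ext\mathcal E\otimes\mathcal L_\mu$. Here $\mathcal L_\mu$ is the line bundle of functions of right weight $\mu$, and $\mathcal E$ is the Atiyah extension of $V\otimes\mathcal O$ by $\Omega^1_{\mathcal B}$. At the fixed point $w$, the torus acts on $\mathcal L_\mu$ with weight $\mu-w\mu$.

Choose a cocharacter $\gamma$ of $\hat\bT$ which is a negative multiple of $\mu$ under a $W$-invariant inner product. Then $\lp\mu-w\mu,\gamma\rp\leq0$, with equality only for $w\in W_\mu$. The fixed components of $\gamma$ are flag varieties $\mathcal B_w$ of $\hat\bL_\mu$, indexed by $w\in W_\mu\backslash W$. Write the normal bundle of $\mathcal B_w$ as $N_+\oplus N_-$, according to the sign of the $\gamma$-weights.

Stratify $\mathcal B$ by the attracting sets of the $\mathcal B_w$. As in \cite{Tel}, we filter the local cohomology of $\mathcal F$ along a stratum by the order of the pole, and then by the order of vanishing along $\mathcal B_w$. These filtrations are finite in each $\gamma$-weight. Up to a shift, the graded pieces are the cohomology groups on $\mathcal B_w$ of
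\[ \mathcal F\otimes\Sym N_+^*\otimes\bigoplus_{n\geq0}(\Sym^nN_-^*)^*\otimes\det N_-. \]
On $\mathcal B_w$ we have $\mathcal E=\mathcal E_w\oplus N_+^*\oplus N_-^*$, where $\mathcal E_w$ is the Atiyah extension of $\mathcal B_w$. Also $\ext N_-^*\otimes\det N_-=\ext N_-$. So all $\gamma$-weights are at most zero. Weight zero occurs only for $w=1$, where it contributes $\ext\mathcal E_1\otimes\mathcal L_\mu$.

The bundle $\mathcal L_\mu$ is trivial on $\mathcal B_1$, so $\dim\mathcal H_\mu\leq\dim H^*(\mathcal B_1,\ext\mathcal E_1)$. Filtering $\ext\mathcal E_1$ gives a spectral sequence with first page $H^*(\mathcal B_1,\Omega^*)\otimes\ext V$, whose differential is the Koszul differential for the Chern class map. Since $p>C$, the first factor is the coinvariant algebra of $W_\mu$. As in Proposition \ref{prop:levi}, the second page has dimension $2^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
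Conjugation defines a vector field on $Y$ with coefficients in $S$. Let $\mathcal K_Y=\Omega^*_Y\otimes S$ be its Koszul complex, whose differential is contraction (\cite{CL}). Put $\mathbb H(Y)=\mathbb H^*(Y,\mathcal K_Y)^{\hat\bT}=\bigoplus_\mu\mathbb H_\mu$. This is an $S$-algebra, with a homomorphism to $\mathcal H$. For a Levi subgroup $\bL$, the analogous variety $Y_L$ is closed in $Y$. In particular $Y_T=\hat\bT$, and restriction gives a homomorphism of graded algebras
\begin{equation}\label{restr}
\mathbb H(Y)\longrightarrow\mathbb H(\hat\bT)=\Omega[X_*].
\end{equation}

\emph{Step 1: localization.} Let $\fp$ be a prime of $S$ of height at most one, and let $\bL$ be the Levi subgroup whose roots lie in $\fp$. We claim that $\mathcal K_Y\to\mathcal K_{Y_L}$ is a quasi-isomorphism after localizing at $\fp$.

Cover $Y$ by the affine charts $w\hat{\mathbf U}^-\hat\bT$ with $w\in W$. On such a chart, $s\in\hat\bT$ scales the root coordinates $y_\beta$ by the roots $w\beta$, and translates the factor $\hat\bT$ by $w^{-1}(s)s^{-1}$. Suppose $w\notin W_L$. Then the chart does not meet $Y_L$, and $(w-1)V\not\subseteq\fp$. So one component of the vector field is a unit at $\fp$, and $\mathcal K_Y$ is acyclic there. Suppose $w\in W_L$. Then $Y_L$ is cut out by the $y_\beta$ with $\beta$ not a root of $\hat\bL$. The corresponding components of the vector field are unit multiples of these $y_\beta$. This proves the claim.

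\emph{Step 2: freeness.} Taking $\fp=0$ shows that $\mathbb H_\mu$ has generic rank $2^r$. The hypercohomology spectral sequence is $S$-linear and starts from $\mathcal H_\mu\otimes S$, which is free of rank at most $2^r$ by Lemma \ref{lem:size}. A nonzero differential would lower the rank, so the spectral sequence degenerates. Hence $\mathbb H_\mu$ is free and $\mathbb H(Y)/V\mathbb H(Y)=\mathcal H$. Moreover \eqref{restr} is injective, and its image is determined by its localizations at height one primes. By Step 1, it remains to show that for $\Phi_L=\{\pm\alpha\}$ the image of $\mathbb H(Y_L)$ is defined by the conditions \eqref{defA} for $\alpha$.

\emph{Step 3: semisimple rank one.} The group $\hat\bL$ is the quotient of $\mathrm{SL}_2\times\hat\bT'$ by a central subgroup of order at most $2$, where $\hat\bT'$ is a torus. Taking invariants, we may assume that $\hat\bL=\mathrm{SL}_2\times\hat\bT'$. Then $Y_L=(\mathbf A^2\smallsetminus0)\times\hat\bT'$. In coordinates $(x,y)$ on $\mathbf A^2$, the torus $\hat\bT$ is the locus $y=0$, conjugation fixes $x$, and the vector field is a unit times $\alpha\,y\partial_y$.

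On $\{x\neq0\}$, the invariant part of the Koszul complex has cohomology $\Omega[X_*]$. On $\{xy\neq0\}$ there is the additional invariant form $\dd y/y$, and the cohomology is $\Omega[X_*]/\alpha$. On $\{y\neq0\}$, the cohomology is the submodule of $\Omega[X_*]/\alpha$ consisting of the forms regular at $x=0$. By the Mayer--Vietoris sequence, $\mathbb H(Y_L)$ consists of the elements of $\Omega[X_*]$ whose reduction modulo $\alpha$ is regular at $x=0$.

Now $z^\mu$ vanishes to order $\lp\alpha,\mu\rp$ at $x=0$, and $i_{\check\alpha}$ extracts the coefficient of $\dd x/x$ up to a unit. So these are exactly the conditions \eqref{defA}. We conclude that $\mathbb H(Y)=\bbA$, and therefore $\mathcal H=A$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:lazard}}\label{app}

Let $N$ be a small bound for the heights of the modules under consideration, and put $s=p/2h-1$. By \eqref{H} we may assume that $s\geq2d+5N$.

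\emph{Step 1: a valuation.} Choose a basis $(e_i)$ of $\fu$ adapted to the lower central series of $\bar\fu$. Set $\omega(e_i)=j/2h$ if $\bar e_i$ lies in the $j$th term of this series but not in the next. Extend $\omega$ to $\fu$ by $\omega(\sum_i\lambda_ie_i)=\min_i(\operatorname{val}\lambda_i+\omega(e_i))$. Since $1/2h\leq\omega(e_i)\leq1/2$, we have $\omega([x,y])\geq\omega(x)+\omega(y)$, and homomorphisms of Lie lattices do not decrease $\omega$.

This valuation is saturated. Hence $U=\exp\fu$ is a saturated $p$-valued group with ordered basis $(\exp e_i)$ (\cite[IV.3.2]{Laz}). Let $R_1=\bbZ_p[[U]]$, and let $R_2$ be the completed enveloping algebra of $\fu$. Both are filtered by $\omega$, with $p$ in degree $1$. They are topologically free on the ordered monomials in the $\exp(e_i)-1$ and in the $e_i$, respectively. Both have the enveloping algebra of $\operatorname{gr}\fu$ as associated graded ring (\cite[III.2.3]{Laz}).

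\emph{Step 2: truncation.} The terms of degree $n$ in the Hausdorff series have denominators of valuation at most $(n-1)/(p-1)$. For $n\geq p$ they therefore take values in $\Fil^sR_2$. It follows that $\exp x\mapsto\sum_{n<p}x^n/n!$ is a homomorphism $U\to(R_2/\Fil^s)^\times$. It induces a filtered isomorphism
\begin{equation}\label{trunc}
R_1/\Fil^s\ \cong\ R_2/\Fil^s,
\end{equation}
because it sends $\exp(e_i)-1$ to $e_i$ plus higher terms. This isomorphism is natural in $\fu$ and respects the coproducts modulo $\Fil^s$. For a chain $(M_j)$ as in the definition of height, we have $\Fil^tR_2\cdot M_j\subseteq M_{j+\lceil t\rceil}$. So $M$ is a module over the ring \eqref{trunc}.

\emph{Step 3: cochains of bounded order.} Consider the normalized bar complexes of $R_1$ and $R_2$, with values in $M$. Let $B_{\nu,D}(M)$, for $\nu=1,2$, be the subcomplex of those cochains $\phi$ which satisfy $\phi(\Fil^t)\subseteq M_{\lceil t-D\rceil}$ for all $t$. Here $M_j=M$ for $j\leq0$. We claim that for $D\geq d$, the complex $B_{1,D}(M)$ computes $H^*(U,M)$, and $B_{2,D}(M)$ computes $H^*(\fu,M)$ via antisymmetrization.

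The chain $(M_j)$ filters $B_{\nu,D}(M)$, with graded pieces $B_{\nu,D+j}(k)\otimes M_j/M_{j+1}$. So we may assume that $M=k$. As $D$ varies, the complexes $B_{\nu,D}(k)$ filter the complex of all continuous cochains. The associated graded complex is the bar complex of the enveloping algebra of $\operatorname{gr}\bar\fu$. Antisymmetrization maps it quasi-isomorphically to $\ext(\operatorname{gr}\bar\fu)^*$, which lives in degrees at most $\sum_i\omega(e_i)\leq d$. This proves the claim.

\emph{Step 4: conclusion.} Cochains in $B_{\nu,D}(M)$ vanish on $\Fil^{D+N}$. So \eqref{trunc} gives $B_{1,D}(M)=B_{2,D}(M)$ whenever $D+N\leq s$, and we obtain the desired isomorphism. It has the following description, which does not involve the chain. Every class is represented by a cocycle vanishing on $\Fil^{d+N}$. Any cocycle vanishing on $\Fil^{s-N}$ is a cocycle for both algebras, and its two classes correspond. Naturality follows.

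Finally, the cup product of two cocycles vanishing on $\Fil^{d+N}$ vanishes on $\Fil^{2d+3N}$. It is given by the same formula for both algebras, and it takes values in a module of height at most $2N$. Since $2d+3N\leq s-2N$, the isomorphism respects cup products. \qed

\begin{thebibliography}{LLMPQ}

\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings: theory and applications}, Grad. Texts in Math. 248, Springer, 2008.

\bibitem[BK]{BK} P.~Belkale and S.~Kumar, \emph{Eigenvalue problem and a new product in cohomology of flag varieties}, Invent. Math. \textbf{166} (2006).

\bibitem[Bot]{Bott} R.~Bott, \emph{Homogeneous vector bundles}, Ann. of Math. \textbf{66} (1957).

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[CL]{CL} J.~Carrell and D.~Lieberman, \emph{Holomorphic vector fields and Kaehler manifolds}, Invent. Math. \textbf{21} (1973).

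\bibitem[DEG]{DEG} A.~Dotto, M.~Emerton and T.~Gee, \emph{A categorical $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$}, arXiv:2603.26887.

\bibitem[DLH]{DLH} A.~Dotto and B.~V.~Le Hung, \emph{Cohomology of $p$-adic Chevalley groups}, arXiv:2507.13500.

\bibitem[EGH]{EGH} M.~Emerton, T.~Gee and E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[GG]{GG} O.~Garaialde Oca\~na and J.~Gonz\'alez-S\'anchez, \emph{Transporting cohomology in Lazard correspondence}, arXiv:1405.4654.

\bibitem[Her]{Her} F.~Herzig, \emph{A Satake isomorphism in characteristic $p$}, Compos. Math. \textbf{147} (2011).

\bibitem[HKN]{HKN} A.~Huber, G.~Kings and N.~Naumann, \emph{Some complements to the Lazard isomorphism}, Compos. Math. \textbf{147} (2011).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

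\bibitem[Kos]{Kos} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961).

\bibitem[KOS]{KOS} K.~Kozio{\l}, R.~Ollivier and J.~Stockton, \emph{Parahoric Hecke Ext-algebras in characteristic $p$}, Trans. Amer. Math. Soc. \textbf{379} (2026), 6297--6363.

\bibitem[KP]{KP} K.~Kozio{\l} and C.~P\'epin, \emph{Derived Satake morphisms for $p$-small weights in characteristic $p$}, arXiv:2407.11269.

\bibitem[Laz]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem[LLMPQ]{LLMPQ} D.~Le, B.~V.~Le Hung, S.~Morra, C.~Park and Z.~Qian, \emph{Moduli of Fontaine--Laffaille representations and a mod-$p$ local-global compatibility result}, arXiv:2109.02720.

\bibitem[Lee]{Lee} H.~Lee, \emph{Spectral mod $p$ Satake isomorphism for $\mathrm{GL}_n$}, arXiv:2402.14011.

\bibitem[OS]{OS} R.~Ollivier and P.~Schneider, \emph{The modular pro-$p$ Iwahori--Hecke Ext-algebra}, Proc. Sympos. Pure Math. \textbf{101} (2019).

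\bibitem[PT]{PT} P.~Polo and J.~Tilouine, \emph{Bernstein--Gelfand--Gelfand complexes and cohomology of nilpotent groups over $\bbZ_{(p)}$ for representations with $p$-small weights}, Ast\'erisque \textbf{280} (2002).

\bibitem[Ron]{Ron} N.~Ronchetti, \emph{A Satake homomorphism for the mod $p$ derived Hecke algebra}, arXiv:1808.06512.

\bibitem[Sch]{Sch} P.~Schneider, \emph{Smooth representations and Hecke modules in characteristic $p$}, Pacific J. Math. \textbf{279} (2015).

\bibitem[Tel]{Tel} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000).

\bibitem[UGA]{UGA} University of Georgia VIGRE Algebra Group, \emph{On Kostant's theorem for Lie algebra cohomology}, Contemp. Math. \textbf{478} (2009).

\bibitem[Ven]{Ven} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi \textbf{7} (2019), e7.

\end{thebibliography}

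\end{document}
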